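\documentclass[12pt, reqno]{amsart}
\usepackage[a4paper, centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\frakS}{\mathfrak{S}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\cris}{\mathrm{cris}}
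\newcommand{\dR}{\mathrm{dR}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tube}{\mathopen{]}S\mathclose{[}}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}

\begin{document}

\title{Hodge loci in $p$-adic families and formal schemes.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a $p$-adic counterpart of the theorem of Cattani--Deligne--Kaplan. Take a smooth proper family over a $p$-adic formal scheme, or a crystalline local system on a smooth one, and a Frobenius invariant crystalline class at a closed point. We show that every component of the Hodge locus of this class is the generic fiber of a closed formal subscheme, and that the \'etale realization of the class is integral on only finitely many components. There is no restriction on the Hodge--Tate weights, on the ramification or on $p$. We also prove the corresponding statement in characteristic $p$ for convergent isocrystals. Both results rest on an algebraicity theorem for the polar parts of Witt vector expansions.
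\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
In a family of complex projective varieties, the locus where a flat cohomology class is a Hodge class is defined by the vanishing of periods. Periods are transcendental functions, so this locus has no evident reason to be better than analytic. Weil observed that the Hodge conjecture would force it to be algebraic \cite{Wei79}, and Cattani, Deligne and Kaplan proved this unconditionally \cite{CDK95}. Their theorem comes with a finiteness statement: the locus of integral Hodge classes of bounded norm has finitely many components.

The same question arises over a $p$-adic base. By the work of Berthelot and Ogus \cite{BO83,Ogu84}, a crystalline class at a point $s$ of the special fiber spreads to a horizontal de Rham class on the whole tube of $s$. Its Hodge locus is defined by power series that converge on an open polydisc and have unbounded denominators, the first example being $\log(1+t)$. On a tube, the role of the algebraic functions is played by the completed local ring of the base at $s$. We will show that these functions suffice to define each component of the Hodge locus.

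\subsection{Why should $p$-adic Hodge loci be formal?}
Call a subset of the tube \emph{formal} if it is the zero set of an ideal of the completed local ring. This is a strong condition. A formal set has finitely many irreducible components, and each has a reduction modulo $p$ of the same dimension. A general analytic subset, such as the zero set of $\log(1+t)$, need not lie in the zero set of any nonzero bounded function.

One reason to expect formality is the $p$-adic variational Hodge conjecture of Fontaine--Messing (see \cite[\S 1]{BEK14} and \cite[Conjecture 9.2]{MP12}). For the class of an algebraic cycle in a projective family, it predicts through the countability of Hilbert schemes that the components of the Hodge locus are branches of algebraic subvarieties, and hence formal. For a general Frobenius invariant class, formality is the most that one can ask for.

\begin{example}\label{example}
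Consider the $1$-motive $[\Z^2\to\mathbb{G}_m]$ given by the coordinates $q_1,q_2$ of $\mathbb{G}_m^2$, on the tube of $(1,1)$. A pair $(a,b)\in\Z_p^2$ defines a Frobenius invariant class, whose Hodge locus is
\[a\log q_1+b\log q_2=0.\]
The \'etale realization of the class is integral exactly where $q_1^aq_2^b=1$. For $(a,b)\neq0$ the Hodge locus has infinitely many components, so it is not formal as a whole. Each component is formal, but is not algebraic when $a$ and $b$ are linearly independent over $\Q$.
\end{example}

Formality has been known when the class is governed by a representable deformation problem. This is the case for Chern classes of line bundles \cite{Del81}, \cite[Theorem 3.8]{BO83}, and for homomorphisms of $p$-divisible groups \cite[Proposition 2.9 and Chapter 5]{RZ96}. The most general result of this kind that we know is due to Gardner and Madapusi \cite{GM24}, who represent the sections of prismatic $F$-gauges with Hodge--Tate weights at most $1$; see \cite{Mad22} for the application to special cycles. They point out that this bound seems essential for representability. For classes in $H^{2i}$ it requires $h^{a,b}=0$ whenever $a+b=2i$ and $|a-b|>2$, which already fails for $H^4$ of a sextic fourfold.

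For arbitrary weights, Hodge loci have been studied as analytic spaces, for instance in \cite{Ogu84}, \cite[\S 9]{MP12} and \cite{HK26}. The theorems of \cite{BEK14,Mor19,AMMN22} lift $K$-theory classes formally over a given base, but do not describe the locus over which their hypotheses hold. To our knowledge, both formality and finiteness were open in this generality.

\subsection{The main result.}\label{section main result}
Let $k$ be a perfect field of characteristic $p$ and let $W=W(k)$. Let $\frakS$ be a $p$-adic formal scheme locally of finite type over $W$, with special fiber $S$ and rigid generic fiber $\frakS_\eta$. We work in one of two situations.
\begin{enumerate}
\item[(G)] We are given a smooth proper morphism $\pi\colon\calY\to\frakS$ and an integer $i\geq0$. We let $\bbL$ be $R^{2i}\pi_{\eta*}\Z_p(i)$ modulo torsion, and we let $\calE$ be the $2i$-th higher direct image convergent $F$-isocrystal \cite[\S 3]{Ogu84}, \cite{Xu19}, with its Hodge filtration and twisted by $(i)$.
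\item[(L)] The formal scheme $\frakS$ is smooth over the ring of integers of a finite totally ramified extension of $W[1/p]$. We are given a crystalline $\Z_p$-local system $\bbL$ on $\frakS_\eta$, associated with a filtered convergent $F$-isocrystal $\calE$ \cite[\S V]{Fal89}, \cite[\S 2]{GR24}.
\end{enumerate}
In (G) the base may be singular and arbitrarily ramified.

Fix $s\in S(k)$. Let $A=\widehat{\calO}_{\frakS,s}$, and let $X=(\Spf A)^{\mathrm{rig}}$ be the tube of $s$. Its points are the maximal ideals of $A[1/p]$. A vector $v$ in the fiber $\calE_s$ extends uniquely to a horizontal section of $\calE$ on $X$, and we put
\[\Hdg(v)=\{x\in X\mid v(x)\in\Fil^0\calE_x\}.\]
The de Rham comparison isomorphism takes $v(x)$ to an element $v_x^{\et}\in\bbL_x\otimes B_{\dR}$. When $\varphi(v)=v$, this element lies in $\bbL_x[1/p]$ exactly for $x\in\Hdg(v)$. In that case we define the \emph{integral Hodge locus}
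\[Z(v)=\{x\in X\mid v_x^{\et}\in\bbL_x\},\qquad\text{so that}\qquad\Hdg(v)=\bigcup_{m\geq0}Z(p^mv).\]

\begin{theorem}[Theorem \ref{main theorem}]\label{main intro}
In either situation, let $v\in\calE_s$ satisfy $\varphi(v)=v$.
\begin{enumerate}
\item The set $Z(v)$ is the zero set of an ideal of $A$.
\item The set $Z(v)$ is a finite union of connected components of $\Hdg(v)$.
\item Every connected component and every irreducible component of $\Hdg(v)$ is the zero set of an ideal of $A$.
\end{enumerate}
\end{theorem}

\begin{remark}
The theorem has content even for isolated points. Their residue fields can be arbitrarily ramified, and it says that $v$ is integral at only finitely many of them.
\end{remark}

\begin{remark}
Theorem \ref{main intro} describes reduced loci. Unlike the results quoted above for small weights, it does not identify their closures with the solution of a deformation problem. We do not treat bad reduction, and we do not prove the algebraicity predicted for classes of cycles.
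\end{remark}

\subsection{The methods.}
Embed $X$ in an open polydisc with coordinates $t$, and write $v$ as a tuple $\bv$ of power series. For a point $z$ of the tilted polydisc, we evaluate $\bv$ at the Teichm\"uller lift $[z]$. The \emph{polar size} $\delta(z)$ measures the Teichm\"uller coefficients that multiply negative powers of $p$ in $\bv([z])$.

The connection makes $\delta$ a Lipschitz function of $z$. Our main technical result, Theorem \ref{algebraicity}, says that a Lipschitz polar size is comparable to the absolute value of an ideal $J\subseteq k[[t]]$. This ideal replaces the missing deformation problem. The crystalline comparison theorem, with uniform denominators, places $Z(v)$ in a closed tube around $V(J)$. The Frobenius equation shows that $\bv$ is bounded on a larger open tube. By a theorem of de Jong, $\bv$ is then a regular function on a formal model of that tube. The model is not adic over $\Spf A$, but the closure of $Z(v)$ in it is, because $Z(v)$ stays in the smaller tube. This closure is therefore finite over $\Spf A$.

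Theorem \ref{algebraicity} is patterned on Demailly's approximation of plurisubharmonic functions by ideals \cite{Dem92}, and the ideals that we use are the Frobenius roots of Blickle--Musta\c{t}\u{a}--Smith \cite{BMS08}. H\"older estimates are used in a related way by Berger--Rozensztajn \cite{BR22} to recover a power series field inside its completed perfection. Our use of Frobenius is a form of Dwork's trick.

\subsection{Tate loci in characteristic $p$.}
The ideal $J$ has a meaning of its own, which is our second result. An \emph{arc} at $s$ is a local $k$-algebra map $\gamma\colon\widehat{\calO}_{S,s}\to\bar k[[u]]$. The pullback $\gamma^*\calE$ is a module with connection over $W(\bar k)[[u]][1/p]$. We say that $v$ \emph{extends along} $\gamma$ if it is the value at $u=0$ of a horizontal element of this module.

\begin{theorem}[Theorem \ref{char p theorem}]\label{char p intro}
Let $\calE$ be a convergent isocrystal on a $k$-scheme $S$ of finite type, and let $v\in\calE_s$. There are closed subschemes $S_m\subseteq\Spec\widehat{\calO}_{S,s}$, for $m\geq0$, such that $v$ extends along an arc if and only if the arc factors through some $S_m$.
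\end{theorem}

Here $S_m$ is the locus where the extension has denominator at most $p^m$. On reduced loci, this extends \cite[Proposition 2.9]{RZ96} from $p$-divisible groups to arbitrary isocrystals. The two theorems are compatible: a component of $\Hdg(v)$ of dimension $d$ reduces to a $d$-dimensional formal subscheme of $S$, and $v$ extends along all of its arcs (Corollary \ref{specialization}).

\section{Notation}
Let $K_0=W[1/p]$, and let $C$ be a completed algebraic closure, with $|p|=p^{-1}$. Let $L=C^\flat$, with $|a|=|a^\sharp|$, valuation ring $O_L$ and maximal ideal $\frakm_L$. Let $\Ainf=W(O_L)$. The kernel of $\theta\colon\Ainf\to O_C$ is generated by $\xi=p-[p^\flat]$. Rigid spaces are over $K_0$, and their points are the classical ones unless we say otherwise. The size of a tuple or of a matrix, in any of the senses used below, is the maximum of the sizes of its entries.

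We let $\bbD$ be the open unit polydisc with coordinates $t=(t_1,\dots,t_n)$, and we put $\bbD^\flat=(\frakm_L)^{\oplus n}$. We let $\phi$ be the Frobenius lift with $\phi(t_a)=t_a^p$ that extends the Frobenius of $W$. For an ideal $J\subseteq k[[t]]$ and $z\in\bbD^\flat$, we write $|J(z)|=\max_{h\in J}|h(z)|$. The maximum can be taken over any set of generators.

We will use two results from commutative algebra and formal geometry. The first is Chevalley's lemma \cite[Lemma 7]{Che43}: if $I_1\supseteq I_2\supseteq\cdots$ are ideals with intersection $J$ in a complete Noetherian local ring with maximal ideal $\frakm$, then for each $l$ we have $I_M\subseteq J+\frakm^l$ for large $M$. The second is the following theorem of de Jong.

\begin{theorem}[{\cite[Lemma 7.1.9 and Theorem 7.4.1]{dJ95}}]\label{de Jong}
Let $E$ be a normal local domain in which $p\neq0$, finite over a power series ring in finitely many variables over $W$. Put $X_E=(\Spf E)^{\mathrm{rig}}$. The points of $X_E$ are the maximal ideals of $E[1/p]$, with the same completed local rings, and $E$ is the ring of analytic functions on $X_E$ bounded by $1$.
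\end{theorem}

In particular $X_E$ is normal and connected, and hence irreducible.

\section{Theory of polar parts}
This section concerns power series only. We define the polar size, we show that it is algebraic whenever it is Lipschitz, and we relate it to boundedness in the presence of a Frobenius equation.

\subsection{The polar size}
Every $b\in\Ainf[1/p]$ has a unique expansion $b=\sum_{\nu\gg-\infty}p^\nu[b_\nu]$ with $b_\nu\in O_L$. For real $r>0$ put
\[\|b\|_r=\sup_\nu p^{-\nu}|b_\nu|^r.\]
This is a power of one of the Gauss norms of \cite[\S 1.4]{FF18}. It is a multiplicative ultrametric norm that extends the absolute value of $K_0$. We let $B_r$ be the completion of $\Ainf[1/p]$ for this norm. For $r'\geq r$ we have $\|b\|_{r'}\leq\|b\|_r$, so there is a map $B_r\to B_{r'}$. We also have $\|\varphi(b)\|_r=\|b\|_{pr}$, so $\varphi$ extends to $B_r$. Finally $|\theta(b)|\leq\|b\|_1$, so $\theta$ extends to $B_1$.

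\begin{definition}
The \emph{polar size} of $b\in\Ainf[1/p]$ is $\delta(b)=\max_{\nu<0}|b_\nu|\in[0,1]$.
\end{definition}

\begin{lemma}\label{polar lemma}
The function $\delta$ extends continuously to each $B_r$, compatibly with the maps $B_r\to B_{r'}$. For $a,b\in B_r$ the following hold.
\begin{enumerate}
\item Both $\delta(a\pm b)$ and $\delta(ab)$ are at most $\max(\delta(a),\delta(b))$.
\item We have $\delta(b)^r\leq p^{-1}\|b\|_r$.
\item We have $\|b\|_{pr}\leq\max\bigl(1,\ \delta(b)^{(p-1)r}\|b\|_r\bigr)$.
\end{enumerate}
\end{lemma}
\begin{proof}
First take $a,b\in\Ainf[1/p]$, and let $\varpi\in O_L$ be nonzero. An element lies in $[\varpi]\Ainf[1/p]$ if and only if all its coefficients have absolute value at most $|\varpi|$. Adding an element of $\Ainf$ does not change the coefficients of negative index. Hence
\[\{b\mid\delta(b)\leq|\varpi|\}=\Ainf+[\varpi]\Ainf[1/p].\]
This is a subring, and $|L^\times|$ is dense in $\mathbb{R}_{>0}$, so (1) follows.

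For $\nu<0$ we have $|b_\nu|^r\leq p^\nu\|b\|_r$, which gives (2). The term $p^{-\nu}|b_\nu|^{pr}$ is at most $1$ for $\nu\geq0$, and at most $\delta(b)^{(p-1)r}p^{-\nu}|b_\nu|^r$ for $\nu<0$, which gives (3). By (1) and (2) we have $|\delta(a)-\delta(b)|\leq\delta(a-b)\leq\|a-b\|_r^{1/r}$. So $\delta$ extends to $B_r$, and the inequalities persist by continuity.
\end{proof}

We will evaluate analytic functions at points with coordinates in $B_r$. Let $V$ be a Weierstrass domain in a closed unit polydisc, and let $b$ be a tuple in $B_r$ that satisfies the inequalities defining $V$ for the norm $\|\cdot\|_r$. Evaluation at $b$ is a continuous ring map $\calO(V)\to B_r$. Since the norm is multiplicative,
\begin{equation}\label{evaluation}
\|g(b)\|_r\leq\sup_V|g|\qquad\text{for all }g\in\calO(V).
\end{equation}
In particular, for $g\in\calO(\bbD)$ and $z\in\bbD^\flat$, the value $g([z])$ at $[z]=([z_1],\dots,[z_n])$ is defined in every $B_r$. It satisfies $\phi(g)([z])=\varphi(g([z]))$.

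\begin{definition}
For a finite tuple $g$ in $\calO(\bbD)$, put $\delta_g(z)=\delta(g([z]))$. We say that $g$ is \emph{Lipschitz} if
\[\delta_g(z')\leq\max\bigl(\delta_g(z),|z'-z|\bigr)\qquad\text{for all }z,z'\in\bbD^\flat.\]
\end{definition}

\subsection{Lipschitz implies algebraic}
Every $a\in k[t^{1/p^\infty}]$ is uniquely a finite sum
\[a=\sum_\alpha a_\alpha t^\alpha,\qquad a_\alpha\in k[t],\quad\alpha\in\bigl(\Z[1/p]\cap[0,1)\bigr)^n.\]
We call the polynomials $a_\alpha$ the \emph{components} of $a$. Clearly $|a(z)|\leq\max_\alpha|a_\alpha(z)|$ for $z\in\bbD^\flat$. The next lemma is a converse, with a loss that does not depend on the roots of $t$ that occur in $a$.

\begin{lemma}\label{components}
Let $z\in\bbD^\flat$, and let $\eps\in|L^\times|$ with $\eps<1$. Suppose that $|a(z')|\leq c$ whenever $|z'-z|\leq\eps$. Then $|a_\alpha(z)|\leq c\,\eps^{-n}$ for every $\alpha$.
\end{lemma}
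\begin{proof}
Choose a power $Q$ of $p$ such that $a$ is a polynomial in $y=t^{1/Q}$, and put $\zeta=z^{1/Q}$. Write $a=\sum_\beta c_\beta(y-\zeta)^\beta$ with $c_\beta\in L$. The polydisc $|t-z|\leq\eps$ is the polydisc $|y-\zeta|\leq\eps^{1/Q}$. As $L$ is algebraically closed, the maximum principle gives $|c_\beta|\leq c\,\eps^{-|\beta|/Q}$.

Reduce $a$ modulo the ideal of $L[y]$ generated by the elements $t_j-z_j=(y_j-\zeta_j)^Q$. We obtain
\[\sum_\alpha a_\alpha(z)\,y^{Q\alpha}=\sum_{\beta_1,\dots,\beta_n<Q}c_\beta(y-\zeta)^\beta.\]
This is an equality of polynomials, because both sides have degree less than $Q$ in each variable. On the right we have $|\beta|\leq nQ$, and each $(y-\zeta)^\beta$ has coefficients in $O_L$. So all coefficients are at most $c\,\eps^{-n}$.
\end{proof}

\begin{theorem}\label{algebraicity}
Let $g$ be a Lipschitz tuple in $\calO(\bbD)$. There is an ideal $J\subseteq k[[t]]$ such that
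\[\delta_g(z)^{n+1}\leq|J(z)|\leq\delta_g(z)\qquad\text{for all }z\in\bbD^\flat.\]
\end{theorem}
\begin{proof}
Let $g_N$ be the tuple of Taylor polynomials of $g$ of degree less than $N$, and put $\delta_N=\delta_{g_N}$. For $c\in K_0$ and a multi-index $\beta$, we have $\delta(c[z]^\beta)\leq|z|^{|\beta|}$. By Lemma \ref{polar lemma}, the tail $(g-g_N)([z])$ has polar size at most $|z|^N$, and therefore
\begin{equation}\label{truncation}
\max\bigl(\delta_N(z),|z|^N\bigr)=\max\bigl(\delta_g(z),|z|^N\bigr).
\end{equation}
In particular $\delta_N(z)$ tends to $\delta_g(z)$.

Map $K_0[t]$ to $W(k[t^{1/p^\infty}])[1/p]$ by $t\mapsto[t]$. Let $\Sigma_N\subset k[t^{1/p^\infty}]$ be the finite set of Teichm\"uller coefficients of negative index of the entries of $g_N$. By functoriality of Witt vectors, $\delta_N(z)=\max_{a\in\Sigma_N}|a(z)|$. Let $\mathfrak{j}_N\subseteq k[[t]]$ be the ideal generated by the components of the elements $a^{n+1}$, for $a\in\Sigma_N$. We define
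\[I_M=\sum_{N\geq M}\mathfrak{j}_N,\qquad J=\bigcap_MI_M.\]

We first prove the lower bound. Fix $l\geq1$. By Chevalley's lemma, $\mathfrak{j}_N\subseteq J+(t)^l$ for large $N$. For such $N$,
\[\delta_N(z)^{n+1}\leq|\mathfrak{j}_N(z)|\leq\max\bigl(|J(z)|,|z|^l\bigr).\]
Letting first $N$ and then $l$ tend to infinity gives $\delta_g(z)^{n+1}\leq|J(z)|$.

For the upper bound we may assume that $\delta_g(z)<1$. Choose $\eps\in|L^\times|$ with $\delta_g(z)<\eps<1$. Since $g$ is Lipschitz, $\delta_g\leq\eps$ on the polydisc $|z'-z|\leq\eps$. Choose $M$ with $\max(|z|,\eps)^M\leq\eps$. By \eqref{truncation}, we have $\delta_N\leq\eps$ on this polydisc for all $N\geq M$. Lemma \ref{components}, applied to $a^{n+1}$ with $c=\eps^{n+1}$, gives $|\mathfrak{j}_N(z)|\leq\eps$ for all $N\geq M$. Hence $|J(z)|\leq|I_M(z)|\leq\eps$. We conclude by letting $\eps$ decrease to $\delta_g(z)$.
\end{proof}

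\subsection{Frobenius equations and boundedness}
A bound on the polar size does not in general bound the norm. It does so for solutions of a Frobenius equation.

\begin{lemma}\label{Frobenius lemma}
Let $\Phi\geq1$ and $\eps<1$, and choose an integer $e\geq0$ with $\eps^{(p-1)p^e}\Phi<1$. Let $b$ be a column vector over $B_1$ with $b=F\varphi(b)$, where $F$ is a matrix over $B_1$ with $\|F\|_1\leq\Phi$. If $\delta(b)\leq\eps$, then $\|b\|_1\leq\Phi^{e+1}$.
\end{lemma}
\begin{proof}
For every $r\geq1$ the equation gives $\|b\|_r\leq\Phi\|b\|_{pr}$. Take $r=p^e$. By Lemma \ref{polar lemma}.(3),
\[\|b\|_{pr}\leq\max\bigl(1,\ \eps^{(p-1)r}\Phi\,\|b\|_{pr}\bigr).\]
The choice of $e$ forces $\|b\|_{p^{e+1}}\leq1$. Applying the first inequality $e+1$ times gives the claim.
\end{proof}

\section{Horizontal sections}
In this section $\frakS$ is any $p$-adic formal scheme locally of finite type over $W$, and $\calE$ is any convergent isocrystal on $S$. The case $\frakS=S$ is allowed.

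\subsection{Coordinates}\label{section coordinates}
Our statements are local at $s$. We may thus assume that
\[\frakS=\Spf R,\qquad R=W\langle t_1,\dots,t_n\rangle/(f),\]
for a finite tuple $f$, and that $s$ is the point $t=0$. Inside the closed unit polydisc we have the tubes
\[\tube=\{|f|<1\},\qquad U=\{|f|\leq|p|\}.\]
The first is quasi-Stein and contains $\bbD$. The second is a Weierstrass domain, and it is stable under $\phi$. The tube $X$ is the zero set of $f$ in $\bbD$.

The isocrystal $\calE$ is a vector bundle with integrable connection on $\tube$, whose Taylor isomorphism converges for $|t'-t|<1$ \cite[\S 2.2]{Ber96}. In particular every $v\in\calE_s$ extends uniquely to a horizontal section on $\bbD$, which we still call $v$. For a multi-index $\alpha$, consider the operator
\[P_\alpha=\frac{p^{|\alpha|}}{\alpha!}\nabla(\partial/\partial t)^\alpha\]
on the dual bundle $\calE^\vee$. Convergence of the Taylor isomorphism implies that $P_\alpha\lambda$ tends to $0$ in $\calE^\vee(U)$ for every $\lambda\in\calE^\vee(\tube)$.

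\begin{lemma}\label{coordinates}
There is a finite column $\lambda=(\lambda_j)$ of sections of $\calE^\vee$ on $\tube$ that generates $\calE^\vee$ over $U$, and that satisfies $P_\alpha\lambda=T_\alpha\lambda$ for matrices $T_\alpha$ over $\calO(U)$ that are bounded by $1$ and tend to $0$.
\end{lemma}
\begin{proof}
As $\tube$ is quasi-Stein, finitely many global sections $\lambda'_j$ generate $\calE^\vee$ over $U$. Their span $\Lambda$ over the ring $\calO(U)^\circ$ of functions bounded by $1$ is open in $\calE^\vee(U)$. Choose $N$ such that $P_\beta\lambda'_j\in\Lambda$ for all $j$ and all $|\beta|>N$. Let $\lambda$ consist of the sections $P_\beta\lambda'_j$ with $|\beta|\leq N$. We have $P_\alpha P_\beta=\binom{\alpha+\beta}{\alpha}P_{\alpha+\beta}$. So each entry of $P_\alpha\lambda$ is an integer multiple of an entry of $\lambda$ or lies in $\Lambda$. For any given $m$ it lies in $p^m\Lambda$ once $|\alpha|$ is large.
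\end{proof}

We fix such a $\lambda$. We let $\bv$ be the column of the functions $\lambda_j(v)\in\calO(\bbD)$, and we put $T(t,w)=\sum_\alpha T_\alpha(t)w^\alpha$. This matrix is analytic and bounded by $1$ on $U\times\{|w|\leq1\}$. Since $v$ is horizontal, Taylor's formula reads
\begin{equation}\label{Taylor}
\bv(t+pw)=T(t,w)\,\bv(t)\qquad\text{for }t\in U\cap\bbD,\ |w|\leq1.
\end{equation}

Suppose that $\calE$ has a Frobenius structure and that $\varphi(v)=v$ in $\calE_s$. The isomorphism $\phi^*\calE\to\calE$ then takes $\phi^*v$ to $v$ on $\bbD$, since a horizontal section is determined by its value at the origin. The sections $\phi^*\lambda_j$ generate $\phi^*\calE^\vee$ over $U$. So there is a matrix $F$ over $\calO(U)$ with
\begin{equation}\label{Frobenius}
\bv=F\,\phi(\bv)\qquad\text{on }U\cap\bbD.
\end{equation}
We will not use \eqref{Frobenius} before \S\ref{section Hodge locus}.

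\subsection{Horizontal sections are Lipschitz}
Equation \eqref{Taylor} holds only near $S$. We compensate for this by adding the functions $f/p$ to our tuple.

\begin{proposition}\label{Lipschitz}
For every $m\geq0$, the tuple $g(m)=(p^m\bv,f/p)$ is Lipschitz.
\end{proposition}
\begin{proof}
Write $\bar f$ for the reduction of $f$ modulo $p$. The tuple $f([z])$ lies in $\Ainf$ and reduces to $\bar f(z)$, so $\delta_{f/p}(z)=|\bar f(z)|$.

Let $0<\eps<1$, and suppose that $\delta_{g(m)}(z)\leq\eps$ and $|z'-z|\leq\eps$. We must show that $\delta_{g(m)}(z')\leq\eps$. It is clear that $|\bar f(z')|\leq\eps$.

Choose $r$ with $\eps^r=p^{-1}$. If the reduction modulo $p$ of $b\in\Ainf$ has absolute value at most $\eps$, then $\|b\|_r\leq p^{-1}$. This applies to the entries of $f([z])$ and of $[z']-[z]$. Put $w=([z']-[z])/p$. Then $([z],w)$ satisfies in $B_r$ the inequalities defining $(U\cap\bbD)\times\{|w|\leq1\}$, and we may evaluate \eqref{Taylor} to get
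\[p^m\bv([z'])=T([z],w)\,p^m\bv([z]).\]
By \eqref{evaluation} we have $\|T([z],w)\|_r\leq1$, so $\delta(T([z],w))\leq\eps$ by Lemma \ref{polar lemma}.(2). Now Lemma \ref{polar lemma}.(1) gives $\delta(p^m\bv([z']))\leq\eps$.
\end{proof}

By Theorem \ref{algebraicity}, we can fix ideals $J_m\subseteq k[[t]]$ such that
\begin{equation}\label{Jm}
\delta_{g(m)}(z)^{n+1}\leq|J_m(z)|\leq\delta_{g(m)}(z)\qquad\text{for all }z\in\bbD^\flat.
\end{equation}

\subsection{Being integral is a closed condition}
Put $\overline W=W(\bar k)$. We view an arc $\gamma$ at $s$ as a map $k[[t]]\to\bar k[[u]]$ that kills $\bar f$, and we lift $\gamma(t)$ to a tuple $\tilde\gamma$ in $u\overline W[[u]]$. As $p$ divides $f(\tilde\gamma)$, the lift defines a map $\calO(U)\to\overline W[[u]][1/p]$, and $\gamma^*\calE$ is the base change of $\calE(U)$ along it. The column $\lambda$ identifies $\calE(U)$ with a direct summand of a free module. So $v$ extends along $\gamma$ if and only if the series $\bv(\tilde\gamma)$ have bounded coefficients. Theorem \ref{char p intro} therefore follows from the next statement.

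\begin{theorem}\label{char p theorem}
The entries of $p^m\bv(\tilde\gamma)$ lie in $\overline W[[u]]$ if and only if $\gamma(J_m)=0$.
\end{theorem}
\begin{proof}
Choose a nonzero $\varpi\in\frakm_L$, and embed $\bar k[[u]]$ in $O_L$ by $u\mapsto\varpi$. Let $z\in\bbD^\flat$ be the image of $\gamma(t)$. Then $\bar f(z)=0$. By \eqref{Jm}, we have $\gamma(J_m)=0$ if and only if $\delta(p^m\bv([z]))=0$.

Put $\tilde z=\tilde\gamma([\varpi])$. The entries of $\tilde z-[z]$, of $f([z])$ and of $f(\tilde z)$ lie in $p\Ainf$. So in every $B_r$, equation \eqref{Taylor} expresses each of $\bv(\tilde z)$ and $\bv([z])$ as a matrix of norm at most $1$ times the other. These matrices have polar size at most $p^{-1/r}$. Letting $r$ tend to $0$, we get $\delta(p^m\bv([z]))=\delta(p^m\bv(\tilde z))$.

Let $G=\sum_\nu c_\nu u^\nu$ be an entry of $p^m\bv(\tilde\gamma)$. It remains to see that $\delta(G([\varpi]))=0$ if and only if $G\in\overline W[[u]]$. If $G\in\overline W[[u]]$, then $G([\varpi])\in\Ainf$. Otherwise, let $\nu$ be the least index with $c_\nu\notin\overline W$. The term $c_\nu[\varpi]^\nu$ has polar size $|\varpi|^\nu$. The earlier terms have polar size $0$, and the later ones have polar size at most $|\varpi|^{\nu+1}$. By Lemma \ref{polar lemma}.(1), we get $\delta(G([\varpi]))=|\varpi|^\nu\neq0$.
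\end{proof}

\section{The \'etale realization}
From now on we are in situation (G) or (L), with the coordinates of \S\ref{section coordinates}, and $\varphi(v)=v$. We extract from $p$-adic Hodge theory the two properties of $v^{\et}_x$ that we need.

\subsection{The comparison isomorphisms}
Over the reduced space underlying $\frakS_\eta$, the sheaf $\Fil^0\calE$ is a subbundle of $\calE$ whose formation commutes with pullback. In (G) this holds because the Hodge numbers of the fibers are locally constant, by semicontinuity and \cite[Corollary 1.8]{Sch13}.

For every smooth rigid space $Y$ mapping to $\frakS_\eta$, we have the de Rham comparison isomorphism
\begin{equation}\label{de Rham}
\bbL\otimes\calO\mathbb{B}_{\dR}\simeq\calE\otimes\calO\mathbb{B}_{\dR}
\end{equation}
on the pro-\'etale site of $Y$. It respects connections, filtrations and pullback in $Y$. In (G) this is \cite[Theorem 8.8]{Sch13} together with \cite[Theorem 10.5.1]{SW20}, since the pullback of $\calE$ is relative de Rham cohomology with its Gauss--Manin connection \cite[\S 3]{Ogu84}. In (L) it is induced by the isomorphism that associates $\bbL$ with $\calE$.

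Fix a generator $\epsilon$ of $\Z_p(1)$, and put $\mu=[\epsilon]-1$ and $\tau=\log[\epsilon]$. The ring $B:=B_1$ is the period ring $B^+_{\max}$. Its unit ball $B^\circ$ contains $A_{\cris}$, and $\mu$ divides $\tau$ in $B$. The ring $B$ embeds in $B^+_{\dR}$, and
\begin{equation}\label{fundamental}
B[1/\tau]^{\varphi=1}\cap B_{\dR}^+=\Q_p;
\end{equation}
see \cite[\S\S III.2--III.3]{Col98} and \cite[\S 1.10]{FF18}. The norm $\|\cdot\|_1$ extends multiplicatively to $B[1/\tau]$.

A \emph{tilt} of a point $x\in X$ is an embedding of its residue field $K_x$ in $C$ over $K_0$, together with a point $z\in\bbD^\flat$ such that $z^\sharp=t(x)$. For a tilt $z$, the entries of $f([z])$ lie in $\xi\Ainf$, so
\begin{equation}\label{f small}
\|f([z])\|_1\leq p^{-1}.
\end{equation}
Thus evaluation at $[z]$ is a Frobenius equivariant map $\calO(U)\to B$. We let $\calE_z$ be the base change of $\calE(U)$ along it. This module has a Frobenius, which fixes the element $v([z])$. The Taylor series in $t(x)-[z]\in\Fil^1B_{\dR}^+$ gives an isomorphism
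\begin{equation}\label{Taylor dR}
\calE_z\otimes_BB_{\dR}^+\simeq\calE_x\otimes_{K_x}B_{\dR}^+.
\end{equation}
As $v$ is horizontal, this isomorphism takes $v([z])$ to $v(x)\otimes1$.

\subsection{Uniform denominators}
The first part of the next proposition is the crystalline comparison theorem at $x$. What we have to check is that the constant in the second part does not depend on $x$.

\begin{proposition}\label{uniform}
There is a constant $c$ such that, for every $x\in X$ and every tilt $z$ of $x$, the following hold.
\begin{enumerate}
\item The isomorphisms \eqref{de Rham} and \eqref{Taylor dR} restrict to a Frobenius equivariant isomorphism $\alpha_z\colon\bbL_x\otimes B[1/\tau]\to\calE_z[1/\tau]$.
\item We have $\|\lambda(\alpha_z(\ell))\|_1\leq c$ for all $\ell\in\bbL_x$.
\end{enumerate}
\end{proposition}
\begin{proof}
We begin with (L). By the definition of a crystalline local system, there is a Frobenius equivariant isomorphism $\bbL\otimes\mathbb{B}_{\cris}\simeq\mathbb{B}_{\cris}(\calE)$ that induces \eqref{de Rham}. Here $\mathbb{B}_{\cris}(\calE)$ is obtained by evaluating $\calE$ on $\mathbb{A}_{\cris}$ and inverting $\tau$. Specializing at $x$ gives (1).

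Choose an affinoid perfectoid pro-finite \'etale cover $\Spa(P,P^+)\to\frakS_\eta$ that trivializes $\bbL$ and $\Z_p(1)$. Lift $t$ to a tuple $\tilde t$ in $\mathbb{A}_{\mathrm{inf}}(P^+)$. Let $\mathbb{A}$ be the $p$-adic completion of $\mathbb{A}_{\mathrm{inf}}(P^+)[p^{-1}\ker\theta]$. It receives a map from $\mathbb{A}_{\cris}(P^+)$, and the value of $\calE$ on it is the base change of $\calE(U)$ along $t\mapsto\tilde t$. The values of $\lambda$ on a basis of $\bbL$ are finitely many elements of $\mathbb{A}[1/p\tau]$, so they lie in $(p\tau)^{-N}\mathbb{A}$ for some $N$.

The point $x$ lifts to a map $P\to C$, which sends $\mathbb{A}$ to $B^\circ$ and $\tilde t$ to a tuple $\tilde z$ in $\Ainf$. We have $\tilde z\equiv[z]$ modulo $\xi$. Passing from $\tilde z$ to $[z]$ multiplies the values of $\lambda$ by $T(\tilde z,([z]-\tilde z)/p)$, which has norm at most $1$ by \eqref{evaluation}. So (2) holds with $c=\|p\tau\|_1^{-N}$.

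We turn to (G). Put $R_U=\calO(U)^\circ$. There is a map $R/p\to R_U/p$, and
\[K^\bullet=R\Gamma_{\cris}(\calY_{R_U/p}/R_U)\]
is a perfect complex whose formation commutes with base change \cite[Tag 07MJ]{Sta}. The modules $H^j(K^\bullet)[1/p]$ are the values on $U$ of the higher direct image isocrystals \cite[\S 3]{Ogu84}. So they are projective, and $H^{2i}(K^\bullet)[1/p]=\calE(U)$. Thus $K^\bullet[1/p]$ is the sum of its cohomology modules. It follows that there is an $N$ such that each $p^N\lambda_j$ is induced by a morphism $K^\bullet\to R_U[-2i]$.

Let $\calY_x$ be the fiber of $\calY$ over the $O_C$-point defined by $x$. The maps $R_U\to B^\circ$ and $A_{\cris}\to B^\circ$ respect divided powers, for the ideal $pB^\circ$, and they induce the same map $R/p\to B^\circ/p$. Hence
\[K^\bullet\otimes^{\mathbf{L}}_{R_U}B^\circ\simeq R\Gamma_{\cris}(\calY_{x,O_C/p}/A_{\cris})\otimes^{\mathbf{L}}_{A_{\cris}}B^\circ.\]
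In particular $H_x:=H^{2i}_{\cris}(\calY_{x,O_C/p}/A_{\cris})$ maps to $\calE_z$, and $\|\lambda\|_1\leq p^N$ on its image.

With this identification, (1) is \cite[Theorems 14.5 and 14.6]{BMS18}. The identification with de Rham cohomology used there agrees with \eqref{Taylor dR}. Indeed, both are Galois equivariant and reduce to the identity modulo $\Fil^1$, and $\Fil^1B_{\dR}^+$ has no nonzero Galois invariants.

The comparison isomorphism is constructed in \cite[\S 14]{BMS18} by inverting $\mu$ in the diagram
\[H^{2i}_{\et}(\calY_{x,C},\Z_p)\longrightarrow H^{2i}(\calY_{x,C},\mathbb{A}_{\mathrm{inf}})\longleftarrow H^{2i}(\calY_x,A\Omega)\longrightarrow H_x,\]
where $A\Omega=L\eta_\mu R\nu_*\mathbb{A}_{\mathrm{inf}}$. The cokernel of the middle arrow is killed by $\mu^{2i}$, by \cite[Lemma 6.9]{BMS18}. The Tate twist contributes a factor $\tau^i$. So for $\ell\in\bbL_x$, the element $\mu^{2i}\tau^{-i}\alpha_z(\ell)$ lies in the image of $H_x$. This gives (2) with $c=p^N\|\tau^i\mu^{-2i}\|_1$.
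\end{proof}

\begin{corollary}\label{bound on Z}
We have $v_x^{\et}\in\bbL_x[1/p]$ if and only if $x\in\Hdg(v)$. If $x\in Z(v)$, then $\|\bv([z])\|_1\leq c$ for every tilt $z$ of $x$.
\end{corollary}
\begin{proof}
By \eqref{Taylor dR} we have $v_x^{\et}=\alpha_z^{-1}(v([z]))$, and this lies in $\bbL_x\otimes B[1/\tau]^{\varphi=1}$. It lies in $\bbL_x\otimes B_{\dR}^+$ if and only if $v(x)\in\Fil^0\calE_x$. The first claim now follows from \eqref{fundamental}, and the second from Proposition \ref{uniform}.(2).
\end{proof}

\subsection{Being integral is locally constant}
For $x\in\Hdg(v)$, let $|v_x^{\et}|\in p^\Z\cup\{0\}$ be the norm of $v_x^{\et}$ with respect to the lattice $\bbL_x$.

\begin{proposition}\label{locally constant}
The function $x\mapsto|v_x^{\et}|$ is constant on each connected component of $\Hdg(v)$.
\end{proposition}
\begin{proof}
First let $Y$ be a connected smooth affinoid mapping to $\Hdg(v)$. On $Y$, the section $v$ is horizontal and lies in $\Fil^0\calE$. By \eqref{de Rham} it defines a section of
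\[\Fil^0(\bbL\otimes\calO\mathbb{B}_{\dR})^{\nabla=0}=\bbL\otimes\mathbb{B}^+_{\dR},\]
and hence a section $\beta$ of $\bbL\otimes\widehat{\calO}$. On an affinoid perfectoid pro-finite \'etale cover that trivializes $\bbL$, this section is a tuple of functions. Its absolute value is continuous on the Berkovich spectrum, and does not depend on the trivialization. So $|\beta|$ descends to a continuous function on the Berkovich space of $Y$. At classical points it equals $|v_x^{\et}|$. These points are dense, so $|\beta|$ takes its values in the closed set $p^\Z\cup\{0\}$. As the Berkovich space is connected, $|\beta|$ is constant.

Now let $V$ be an affinoid open subset of $\Hdg(v)$, with its reduced structure. Its ring of functions is excellent of characteristic $0$, so $V$ has a resolution of singularities. By the previous paragraph, our function is constant on each of the finitely many connected components of the resolution. Their images are closed analytic subsets that cover $V$. So the function has finitely many level sets in $V$, each of them closed analytic, and hence each of them open and closed.
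\end{proof}

\section{The Hodge locus.}\label{section Hodge locus}
We can now prove the main theorem. Recall that a subset of $X$ is formal if it is the zero set of an ideal of $A=W[[t]]/(f)$.

\begin{theorem}\label{main theorem}
In situation \textup{(G)} or \textup{(L)}, let $v\in\calE_s$ satisfy $\varphi(v)=v$.
\begin{enumerate}
\item The set $Z(v)$ is formal.
\item The set $Z(v)$ is a finite union of connected components of $\Hdg(v)$.
\item Every connected component and every irreducible component of $\Hdg(v)$ is formal.
\end{enumerate}
\end{theorem}

We prove this through three lemmas. Let $c$ be as in Proposition \ref{uniform}, and choose $m\geq0$ with $c\leq p^m$. Let $h=(h_1,\dots,h_e)$ be a tuple in $W[[t]]$ that lifts a set of generators of $J_m$. Consider the open tube
\[X'=\{x\in X\mid|h(x)|<p^{-1/2}\}.\]

\begin{lemma}\label{two tubes}
We have $|h|\leq p^{-1}$ on $Z(v)$, and $\bv$ is bounded on $X'$.
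\end{lemma}
\begin{proof}
Let $z$ be a tilt of $x\in X$. We have $h_b([z])\equiv[\bar h_b(z)]$ modulo $p\Ainf$. Applying $\theta$, we find that
\begin{equation}\label{untilt}
\max\bigl(|h(x)|,p^{-1}\bigr)=\max\bigl(|J_m(z)|,p^{-1}\bigr).
\end{equation}

Suppose that $x\in Z(v)$. By Corollary \ref{bound on Z} and \eqref{f small}, the tuple $g(m)=(p^m\bv,f/p)$ satisfies $\|g(m)([z])\|_1\leq1$. By Lemma \ref{polar lemma}.(2), we get $\delta_{g(m)}(z)\leq p^{-1}$. Then \eqref{Jm} and \eqref{untilt} give $|h(x)|\leq p^{-1}$.

Suppose that $x\in X'$. By \eqref{untilt} we have $|J_m(z)|<p^{-1/2}$. By \eqref{Jm}, the vector $b=p^m\bv([z])$ satisfies $\delta(b)\leq p^{-1/(2n+2)}$. By \eqref{f small} we may evaluate \eqref{Frobenius} at $[z]$, which gives $b=F([z])\varphi(b)$ with $\|F([z])\|_1\leq\sup_U|F|$. Lemma \ref{Frobenius lemma} now bounds $\|b\|_1$ independently of $x$. Since $p^m\bv(x)=\theta(b)$, this bounds $|\bv(x)|$.
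\end{proof}

The space $X'$ is the generic fiber of $\Spf A'$, where
\[A'=A[[y_1,\dots,y_e]]/(py_1-h_1^2,\dots,py_e-h_e^2).\]
If $X'$ is empty then so is $Z(v)$, so we may assume that $A'$ is a local ring. By a \emph{chart} we mean a normal domain $E$ in which $p\neq0$, together with a finite map $A'\to E$. A chart is a complete local ring to which Theorem \ref{de Jong} applies, and $X_E$ maps to $X'$.

\begin{lemma}\label{charts}
The set $Z(v)$ is the union of the images of $X_E$ for finitely many charts $E$.
\end{lemma}
\begin{proof}
Let $E_0$ be a finite $A'$-algebra, and let $\mathfrak{a}\subseteq E_0$ be an ideal. Consider the minimal primes $\mathfrak{p}$ over $\mathfrak{a}$ that do not contain $p$. By excellence, the normalizations of the rings $E_0/\mathfrak{p}$ are finitely many charts. The images of their generic fibers cover exactly the zero set of $\mathfrak{a}$. We use this construction twice.

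Taking $E_0=A'$ and $\mathfrak{a}=0$, we cover $X'$ by finitely many charts $E_1$. By Lemma \ref{two tubes} and Theorem \ref{de Jong}, the entries of $\bv$ pull back to elements of $E_1[1/p]$. The linear forms on $\calE$ that vanish on $\Fil^0\calE$ are generated by finitely many $R[1/p]$-linear combinations of the $\lambda_j$. So $\Hdg(v)$ is the zero set of finitely many $R[1/p]$-linear combinations of the entries of $\bv$. Its preimage in $X_{E_1}$ is therefore the zero set of an ideal of $E_1$.

Applying the construction to these ideals, we write $\Hdg(v)\cap X'$ as the union of the images of finitely many $X_E$. Each $X_E$ is connected. By Proposition \ref{locally constant}, its image is contained in $Z(v)$ or disjoint from it. Since $Z(v)\subseteq\Hdg(v)\cap X'$ by Lemma \ref{two tubes}, we may keep the charts of the first kind.
\end{proof}

\begin{lemma}\label{finite}
Let $E$ be a chart such that $X_E$ maps to $Z(v)$. Then $h_1,\dots,h_e\in pE$, and $E$ is finite over $A$.
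\end{lemma}
\begin{proof}
By Lemma \ref{two tubes}, the functions $h_b/p$ are bounded by $1$ on $X_E$. By Theorem \ref{de Jong} they lie in $E$. Consequently $y_b=h_b^2/p\in pE$. The maximal ideal of $A'$ is generated by $\frakm_A$ and the $y_b$, so $\frakm_AE=\frakm_{A'}E$. As $E$ is finite over $A'$, it follows that $E/\frakm_AE$ is finite dimensional over $k$ and that $E$ is $\frakm_A$-adically separated. Since $A$ is complete, $E$ is finite over $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main theorem}]
Let $E$ be one of the charts of Lemma \ref{charts}. By Lemma \ref{finite} and lying over, the image of $X_E$ in $X$ is the zero set of the kernel of $A\to E$. This image is irreducible because $X_E$ is. Thus $Z(v)$ is a finite union of irreducible formal sets, which proves (1).

By Proposition \ref{locally constant}, the set $Z(v)$ is a union of connected components of $\Hdg(v)$. Each of these is a union of some of the finitely many irreducible sets just found. This proves (2). It also shows that the connected components and the irreducible components of $Z(v)$ are formal.

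Finally, by Proposition \ref{locally constant} again, any connected component of $\Hdg(v)$ is contained in $Z(p^Nv)$ for some $N$. We obtain (3) by applying the above to $p^Nv$.
\end{proof}

The proof also tells us where the components go in characteristic $p$.

\begin{corollary}\label{specialization}
Let $Z$ be an irreducible component of $\Hdg(v)$ of dimension $d$, and let $\mathfrak{q}\subseteq A$ be the ideal of functions that vanish on $Z$. Then $\Spec A/(\mathfrak{q},p)$ has pure dimension $d$, and $v$ extends along every arc that factors through it. In particular, if $v$ extends along no nonconstant arc at $s$, then $\Hdg(v)$ is discrete and $Z(v)$ is finite.
\end{corollary}
\begin{proof}
After multiplying $v$ by a power of $p$, we may assume that $Z$ is the image of $X_E$ for a chart $E$ as in Lemma \ref{finite}. Then $\mathfrak{q}$ is the kernel of $A\to E$. The ring $A/\mathfrak{q}$ is a complete local domain of dimension $d+1$ in which $p\neq0$, so $A/(\mathfrak{q},p)$ has pure dimension $d$.

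The ring $E$ is finite over its subring $A/\mathfrak{q}$, and $h_b\in pE$. By lying over, each $h_b$ is nilpotent in $A/(\mathfrak{q},p)$. So every arc that factors through this ring kills $J_m$, and $v$ extends along it by Theorem \ref{char p theorem}. If $d\geq1$, the normalization of a one-dimensional integral quotient provides a nonconstant such arc. The last claim follows from this and from Theorem \ref{main theorem}.(2).
\end{proof}

\end{document}
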